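\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

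\begin{document}

\title[Vacuum replacement and a converse to the positive mass theorem]
{Vacuum replacement of matter and a converse to the positive mass theorem in
the asymptotically hyperbolic setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that compactly supported matter which satisfies the dominant energy
condition, strictly at one point, can be removed from an initial data set and
replaced by gravitational waves. The data are unchanged outside a neighborhood
of the matter. No smallness or symmetry is assumed, and the dimension $n\geq3$
and the cosmological constant are arbitrary. It follows that the dominant
energy condition characterizes the local weak limits of vacuum initial data.
We also obtain a converse to the positive mass theorem: every ``hyperboloidal''
vacuum end with Wang's asymptotics and future timelike mass vector agrees near
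infinity with a complete vacuum initial data set on $\bR^n$.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

An initial data set for the Einstein equations is a triple $(M,g,K)$, where
$g$ is a Riemannian metric and $K$ is a symmetric 2-tensor on the manifold $M$.
The constraint equations assign to it a mass density $\mu$ and a current
density $J$. The data are vacuum if both vanish, and they satisfy the dominant
energy condition if $\mu\geq|J|_g$. The positive mass theorem of Schoen and Yau
\cite{SY1,SY2} and Witten \cite{Witten} turns this pointwise condition into the
inequality $E\geq|\vec P|$ for the total energy and momentum of an
asymptotically Euclidean end.

Hypersurfaces that reach null infinity are modeled by asymptotically hyperbolic
``hyperboloidal'' data, for which $K\to g$ at infinity. Their mass goes back to
Wang \cite{Wang} and to Chru\'sciel and Herzlich \cite{CH}. Sakovich \cite{Sak}
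proved $E\geq|\vec P|$ for such data in dimension three by means of the Jang
equation, and Lundberg \cite{Lun} extended her argument to dimensions at most
seven. Building on the work of Brendle and Wang \cite{BW}, Hirsch, Khuri,
Lesourd and Zhang \cite{HKLZ} have recently treated all dimensions; see also
Tsang \cite{Tsang}.

With the inequality established, two questions remain about how much it says.
The first concerns its conclusion. The vector $(E,\vec P)$ consists of the
lowest $n+1$ Fourier modes of a function on the sphere at infinity, the mass
aspect. Does the existence of a regular interior restrict the end in any other
way, in particular if the interior has to be vacuum? The second question
concerns the hypothesis. Is the class of data satisfying the dominant energy
condition really larger than the class of vacuum data, as far as an outside
observer can tell? In this paper we answer both questions in the negative, the
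first one for ends with Wang's asymptotics.

Both are questions about constructing vacuum data. The gluing method of Corvino
\cite{Cor}, Corvino and Schoen \cite{CS}, and Chru\'sciel and Delay \cite{CD}
is perturbative, and it is obstructed by Killing initial data. Czimek and
Rodnianski \cite{CR} discovered that the quadratic terms in the equations can
be used to overcome these obstructions near flat data, and Mao, Oh and Tao
\cite{MOT} gave a spacelike proof and sharpened the result. Behind this lies the
observation of Isaacson \cite{Isa} and Choquet-Bruhat \cite{CB69} that
gravitational waves of high frequency act as null dust. Burnett \cite{Bur}
conjectured a description of all limits that arise in this way. Prescribed
matter has been realized as such a limit by Huneau and Luk \cite{HL} for small
data with a symmetry, by Luk and Rodnianski \cite{LR} for two dusts adapted to
a double null foliation, and by Touati \cite{Tou1,Tou2} for small data without
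symmetry; see the survey \cite{HLsurvey}. For $K=0$, Lohkamp \cite{Loh} showed
that scalar curvature can be lowered by an almost prescribed amount through a
local change of the metric which is small in $C^0$.

Our main result removes matter exactly and locally, from data of any size. We
write $\Phi(g,K)=(\mu,J)$ and allow an arbitrary cosmological constant. The
notion of weak convergence is given in Definition \ref{defWeak}.

\begin{theorem}\label{thMain}
Let $(M,g,K)$ be an initial data set of dimension $n\geq3$ and let
$\Omega\subset M$ be open and connected. Let $\cT=(\mu_0,J_0)$ be a smooth pair
with compact support in $\Omega$ such that $\mu_0\geq|J_0|_g$, with strict
inequality at some point. Then there are smooth data $(g_j,K_j)$ on $M$ which
coincide with $(g,K)$ outside a fixed compact subset of $\Omega$, converge
weakly to $(g,K)$, and satisfy
\[
\Phi(g_j,K_j)=\Phi(g,K)-\cT .
\]
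In particular, the data $(g_j,K_j)$ are vacuum if $\cT=\Phi(g,K)$.
\end{theorem}

The theorem reduces vacuum gluing and fill-in problems, which are equations, to
the corresponding problems with matter, which are inequalities. The ends of the
manifold are left untouched, so all asymptotic charges are preserved exactly.
It also gives the following version of Burnett's conjecture for the constraint
equations.

\begin{cor}\label{corClosure}
An initial data set $(M,g,K)$ satisfies the dominant energy condition if and
only if its restriction to every relatively compact open set $U$ with
$\overline U\neq M$ is a weak limit of vacuum data on $U$.
\end{cor}

We then turn to hyperboloidal data, for which the cosmological constant is
zero. Here the problem with matter can be solved under a single condition on
the mass vectors.

\begin{theorem}\label{thGluing}
Let $(M,g_1,K_1)$ be a vacuum initial data set of dimension $n\geq3$ having an
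end with Wang's asymptotics. Let $(g_2,K_2)$ be other vacuum data on this end,
also with Wang's asymptotics. Assume that the mass vectors satisfy
\[
E_2-E_1>|\vec P_2-\vec P_1| .
\]
Then for every sufficiently large $R$ there are smooth vacuum data on $M$ which
coincide with $(g_1,K_1)$ outside $\{r>R/2\}$ and with $(g_2,K_2)$ on
$\{r\geq2R\}$.
\end{theorem}

\begin{cor}[Converse to the positive mass theorem]\label{corConverse}
Consider a vacuum end with Wang's asymptotics, and suppose that no neighborhood
of infinity in it is a hypersurface of Minkowski spacetime. Then the following
are equivalent.
\begin{enumerate}[(i)]
\item $E>|\vec P|$.
\item The end agrees near infinity with complete data on $\bR^n$ satisfying the
dominant energy condition.
\item The end agrees near infinity with complete vacuum data on $\bR^n$.
\end{enumerate}
\end{cor}

For asymptotically Euclidean ends in dimension three, results of the type of
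Theorem \ref{thGluing} are due to \cite{CR,MOT}. They rely on scaling, which
brings a distant annulus close to flat data.

Let us describe the difficulties that have to be dealt with. The waves we add
have derivatives of order one, so the resulting data are not close to $(g,K)$
in a topology in which the implicit function theorem applies. Moreover, the
error in the constraints is bounded but tends to zero only weakly. We therefore
adapt the waves to the corrected metric, which is itself unknown, and use a
fixed point argument in which weak smallness is enough. Another difficulty is
that the linearized constraints may have a cokernel, as they do in a
Schwarzschild region. We eliminate it by varying the amplitudes of the waves in
a ball where the energy condition is strict. Finally, scaling a hyperboloidal
end does not produce nearly flat data. Instead we bend the hypersurface along a
large sphere, after which the mass aspect appears as a small perturbation of
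the boundary data of a flat domain.

We stress two limitations. Our results are about initial data, and we make no
claim about the convergence of their spacetime developments. Also, the proof of
Theorem \ref{thGluing} uses Wang's asymptotics, and we do not treat ends with
slower decay.

The paper is organized as follows. Section \ref{secPrelim} contains definitions
and a computation of the quadratic part of the constraints. We construct the
waves in Section \ref{secWaves} and study the linearized problem in Section
\ref{secLinear}. Theorem \ref{thMain} is proved in Section \ref{secExistence},
Corollary \ref{corClosure} in Section \ref{secLimits}, and Theorem
\ref{thGluing} and Corollary \ref{corConverse} in Section \ref{secConverse}.
Two technical lemmas are proved in the appendices.

\section{Preliminaries}\label{secPrelim}

\subsection{Initial data sets}

Manifolds are connected and of dimension $n\geq3$, and data are smooth unless
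stated otherwise. We fix $\Lambda\in\bR$.

\begin{definition}
The \emph{constraint map} $\Phi(g,K)=(\mu,J)$ is given by
\[
\mu=\tfrac12\left(\mathrm{Scal}^g+(\tr^gK)^2-|K|_g^2\right)-\Lambda,\qquad
J=\divg^g\pi,
\]
where $\pi=K-(\tr^gK)g$. A pair $(\mu_0,J_0)$, consisting of a function and a
1-form, is \emph{causal} if $\mu_0\geq|J_0|_g$ and \emph{timelike} if
$\mu_0>|J_0|_g$. The data are \emph{vacuum} if $\Phi(g,K)=0$. They satisfy the
\emph{dominant energy condition} if $\Phi(g,K)$ is causal.
\end{definition}

\begin{definition}\label{defWeak}
A sequence $(g_j,K_j)$ \emph{converges weakly} to $(g,K)$ if $g_j\to g$ locally
uniformly, the first derivatives of $g_j$ and the tensors $K_j$ are locally
uniformly bounded, and $K_j\to K$ in the sense of distributions.
\end{definition}

When we discuss hyperboloidal ends we take $\Lambda=0$. Let $\sigma$ be the
round metric on $\bS^{n-1}$ and let $b=\frac{dr^2}{1+r^2}+r^2\sigma$ be the
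hyperbolic metric. As in \cite{Sak}, the symbol $O^{l,\beta}(r^{-\tau})$
denotes a tensor whose $C^{l,\beta}$ norm on unit balls of $b$ is
$O(r^{-\tau})$. We fix $l\geq6$ and $0<\beta<1$.

\begin{definition}\label{defWang}
Data $(g,K)$ on $(R_0,\infty)\times\bS^{n-1}$ have \emph{Wang's asymptotics} if
\[
g=b+r^{2-n}\mathbf m+O^{l,\beta}(r^{-n-1}),\qquad K-g=O^{l-1,\beta}(r^{-n}),
\]
and the part of $K-b-r^{2-n}\mathbf p$ tangent to the spheres is
$O^{l-1,\beta}(r^{-n-1})$. Here $\mathbf m\in C^{l,\beta}$ and
$\mathbf p\in C^{l-1,\beta}$ are symmetric 2-tensors on $\bS^{n-1}$. The
\emph{mass aspect} and the \emph{mass vector} are
\[
\bM=\tfrac{n-2}{2}\tr^\sigma\mathbf m+\tr^\sigma\mathbf p,\qquad
(E,\vec P)=\frac{1}{(n-1)|\bS^{n-1}|}\int_{\bS^{n-1}}(1,\theta)\,\bM(\theta)\,
d\mu^\sigma .
\]
\end{definition}

We will use the following form of the positive mass theorem, only for the
implication (ii)$\Rightarrow$(i) of Corollary \ref{corConverse}. See
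\cite[Theorem 1.1]{HKLZ}; the equality case is due to Hirsch, Jang and Zhang
\cite{HJZ}.

\begin{theorem}\label{thPMT}
Let $(M,g,K)$ be complete, satisfy the dominant energy condition, and have a
single end, which is vacuum and has Wang's asymptotics. Then $E\geq|\vec P|$.
If $M$ is spin and $E=|\vec P|$, then $(M,g,K)$ is a spacelike hypersurface of
Minkowski spacetime.
\end{theorem}

\subsection{The constraint map in coordinates}

In a chart, put $u=(\partial g,K)$. Then
\begin{equation}\label{eqDiv}
\Phi(g,K)+(\Lambda,0)=\partial_i\left(A^i(g)u\right)+Q(g)(u,u),
\end{equation}
where $Q(g)$ is a symmetric bilinear map depending smoothly on the matrix $g$,
and
\[
A^i(g)u=\left(\tfrac12(g^{ia}g^{jb}-g^{ij}g^{ab})\,\partial_jg_{ab},\;
(g^{ia}\delta^b_c-g^{ab}\delta^i_c)K_{ab}\,dx^c\right).
\]
We will also use the quasilinear form
\begin{equation}\label{eqQuasi}
\Phi(g,K)=P(g)(\partial^2g,\partial K)+F(g,\partial g,K),
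\end{equation}
where $P(g)(\partial^2g,\partial K)=A^i(g)\partial_iu$ and $F$ is smooth. A
formula of the same type holds globally if $\partial$ is replaced by a fixed
connection and $F$ is allowed to depend on the point.

Let $\xi\neq0$ be a covector and let $X,L$ be symmetric 2-tensors. Denote their
restrictions to $\ker\xi$ by $X_T,L_T$. We call $U=(\xi\otimes X,L)$
\emph{characteristic} if $\xi_iA^i(g)U=0$. Explicitly, this means that $X_T$
and $L_T$ are trace free and that $L(\xi^\sharp,\cdot)$ vanishes on $\ker\xi$.

\begin{lemma}\label{lemQuadratic}
If $U=(\xi\otimes X,L)$ is characteristic, then
\[
Q(g)(U,U)=-\left(\tfrac18|\xi|^2|X_T|^2+\tfrac12|L_T|^2,\;
\tfrac12\langle X_T,L_T\rangle\,\xi\right).
\]
\end{lemma}

\begin{proof}
The statement is invariant under linear changes of coordinates, so we may take
$g=\delta$, $\xi=dx^1$ and $\Lambda=0$. Consider the data
$g^t=\delta+t\sin(x^1)X$ and $K^t=t\cos(x^1)L$. By \eqref{eqDiv} we have
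$\Phi(g^t,K^t)=O(t^2)$, and the mean of this pair over a period is
$\frac12t^2Q(\delta)(U,U)+O(t^3)$.

We compute this mean in a second way. The level sets $\Sigma$ of $x^1$ are
flat. Let $\nu$ be their unit normal, $\mathrm{II}$ their second fundamental
form and $H$ their mean curvature. All quantities depend only on $x^1$, so for
$a\geq2$ we have
\begin{align*}
\mu&=-\nu(H)-\tfrac12\left(H^2+|\mathrm{II}|^2\right)
+\tfrac12\left((\tr K^t)^2-|K^t|^2\right),\\
J(\nu)&=-\nu(\tr^\Sigma K^t)+HK^t(\nu,\nu)-\langle\mathrm{II},K^t\rangle,\\
J(\partial_a)&=\nu\left(K^t(\nu,\partial_a)\right)+HK^t(\nu,\partial_a).
\end{align*}
Since $U$ is characteristic, the functions $H$, $\tr^\Sigma K^t$ and
$K^t(\nu,\partial_a)$ are $O(t^2)$. Their derivatives in the direction $\nu$
therefore have mean $O(t^3)$. Furthermore,
$\mathrm{II}=\frac t2\cos(x^1)X_T+O(t^2)$ and
$(\tr K^t)^2-|K^t|^2=-t^2\cos^2(x^1)|L_T|^2+O(t^3)$. Taking the mean gives the
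claim.
\end{proof}

\subsection{Preliminary considerations}\label{secHeuristic}

Lemma \ref{lemQuadratic} suggests that a wave with phase $\varphi/\eps$ and
suitably normalized amplitude $a$ lowers $\Phi$, on average, by the null pair
$a^2(|d\varphi|,d\varphi)$. Every causal pair is pointwise a sum of null pairs,
so one may hope to cancel $\cT$ by superposing finitely many waves. Sections
\ref{secWaves}--\ref{secExistence} make this precise and correct the errors.

In these three sections $(M,g,K)$, $\Omega$ and $\cT$ are as in Theorem
\ref{thMain}. We fix $p>n$ and a connected open set $D$ with smooth, possibly
empty, boundary such that $\supp\cT\subset D\Subset\Omega$. Norms and the
connection $\nabla$ are those of $g$. Elements of $L^p(D)$ are extended to $M$
by zero.

\section{Construction of waves}\label{secWaves}

A \emph{system of waves} is a finite family $(a_A,\varphi_A)$, where
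$a_A\in C_c^\infty(D)$ is nonnegative and $\varphi_A$ is one of the coordinate
functions of a chart containing $\supp a_A$. Its \emph{matter field} and its
\emph{stress} are
\[
\cW_0=\sum_Aa_A^2\,(|d\varphi_A|,d\varphi_A),\qquad
\Theta_0=\sum_Aa_A^2\,\frac{d\varphi_A\otimes d\varphi_A}{|d\varphi_A|}.
\]
They are unchanged if a wave $(a_A,\varphi_A)$ is \emph{rescaled} to
$(c^{-1/2}a_A,c\varphi_A)$ with $c>0$.

\begin{proposition}\label{propDecomp}
There are a ball $B\Subset D$, a continuous symmetric 2-tensor $\Theta$ with
compact support in $D$, and a constant $C_0$, such that for every $\tau>0$
there is a system of waves with the following properties.
\begin{enumerate}[(i)]
\item $|\cW_0-\cT|\leq\tau$ and $|\Theta_0-\Theta|\leq\tau$.
\item $\sum_Aa_A|d\varphi_A|^{1/2}\leq C_0$.
\item $d\varphi_A\neq\pm d\varphi_{A'}$ on $\supp a_A\cap\supp a_{A'}$ whenever
$A\neq A'$.
\item The first $2n$ waves do not depend on $\tau$. Their amplitudes are
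positive on $\overline B$, and the pairs $(|d\varphi_A|,d\varphi_A)$, $A\leq2n$,
span $\bR\oplus T_x^*M$ at every $x\in\overline B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a coordinate ball $B'\Subset D$, with coordinates $y^i$, such that $\cT$
is timelike on its closure. Let $B\Subset B'$, and let $\chi\in C_c^\infty(B')$
be nonnegative and equal to one on $B$. The first $2n$ waves are
$(c\chi,\pm y^i)$. For small $c>0$, the difference $(\tilde\mu,\tilde J)$
between $\cT$ and their matter field is still causal. Let $\Theta$ be the sum of
their stress and of the tensor
\begin{equation}\label{eqStress}
\frac{\tilde J\otimes\tilde J}{|\tilde J|}+\frac{\tilde\mu-|\tilde J|}{n}\,g .
\end{equation}
This tensor is continuous, the first term being zero where $\tilde J=0$.

Cover the support of $(\tilde\mu,\tilde J)$ by small balls in $D$ with centers
$x_\alpha$, so that the multiplicity of the cover is bounded independently of
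the radius. Choose nonnegative $\chi_\alpha$ supported in these balls with
$\sum\chi_\alpha^2\leq1$, and with equality on the support of
$(\tilde\mu,\tilde J)$. At $x_\alpha$ we can write
\[
(\tilde\mu,\tilde J)=|\tilde J|\Big(1,\frac{\tilde J}{|\tilde J|}\Big)
+\frac{\tilde\mu-|\tilde J|}{2n}\sum_{i,\pm}(1,\pm e^i),
\]
where $e^i$ is an orthonormal coframe. For each term $c'(1,\xi)$ of this sum we
add the wave $(\sqrt{c'}\chi_\alpha,\varphi)$, where $\varphi$ is linear in
normal coordinates at $x_\alpha$ and $d\varphi(x_\alpha)=\xi$. Note that
$\sum c'\xi\otimes\xi$ is the value of \eqref{eqStress} at $x_\alpha$. By
uniform continuity (i) holds if the balls are small enough. Properties (ii) and
(iv) are clear. Finally, we rescale the waves one after another so that
$|d\varphi_A|\neq|d\varphi_{A'}|$ wherever the supports meet. This gives (iii).
\end{proof}

We now let the waves depend on an unknown correction of the data. Let $\cV$ be
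a finite dimensional space of smooth pairs with compact support in $B$. It will
be chosen in Proposition \ref{propInverse}, independently of $\tau$. Let $Z$ be
the space of triples $z=(h,k,w)$, where $h\in W^{2,p}$ and $k\in W^{1,p}$ are
symmetric 2-tensors on $M$ supported in $\overline D$, and $w\in\cV$. We use the
two norms
\[
\|z\|_0=\|h\|_{C^1}+\|k\|_{C^0}+|w|,\qquad
\|z\|_1=\|h\|_{W^{2,p}}+\|k\|_{W^{1,p}}+|w| .
\]
Since $p>n$, closed balls for $\|\cdot\|_1$ are compact for $\|\cdot\|_0$.

By (iv), every $w\in\cV$ can be written as
$w=\sum_{A\leq2n}\beta_A(w)(|d\varphi_A|,d\varphi_A)$, where
$\beta_A(w)\in C_c^\infty(B)$ is linear in $w$. Put $\beta_A=0$ for $A>2n$.
There is $\eta_0>0$, independent of $\tau$, such that for $\|z\|_0\leq\eta_0$
the tensor $g+h$ is a metric and the amplitudes
$a_A(w)=(a_A^2+\beta_A(w))^{1/2}$ are smooth in $(x,w)$. For such $z$ we set
\[
\ell_A=|d\varphi_A|_{g+h},\qquad
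\cW(z)=\sum_Aa_A(w)^2\,(\ell_A,d\varphi_A).
\]
Then $\cW(0,0,w)=\cW_0+w$.

Since $n\geq3$, the chart of $\varphi_A$ has two further coordinates $y^1,y^2$.
Apply the Gram--Schmidt process for the metric $g+h$ to $d\varphi_A,dy^1,dy^2$,
and call the last two of the resulting 1-forms $\omega^1,\omega^2$. The tensor
\[
e_A=\tfrac1{\sqrt2}\left(\omega^1\otimes\omega^1-\omega^2\otimes\omega^2\right)
\]
is a smooth function of $x$ and $h(x)$. With respect to $g+h$ it has norm one,
is trace free, and annihilates the gradient of $\varphi_A$. Define
\begin{equation}\label{eqAnsatz}
\begin{split}
g^\eps(z)&=g+h+2\sqrt2\,\eps\sum_Aa_A(w)\,\ell_A^{-1/2}\,e_A\sin(\varphi_A/\eps),\\
K^\eps(z)&=K+k+\sqrt2\sum_Aa_A(w)\,\ell_A^{1/2}\,e_A\cos(\varphi_A/\eps),
\end{split}
\end{equation}
and
\[
\cE_\eps(z)=\Phi\left(g^\eps(z),K^\eps(z)\right)-\Phi(g+h,K+k)+\cW(z)\in L^p(D).
\]

\begin{proposition}\label{propError}
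Fix a system of waves as in Proposition \ref{propDecomp}. There is a constant
$C_1$, depending on the system, such that the following holds for all
sufficiently small $\eps>0$ and all $z$ with $\|z\|_0\leq\eta_0$.
\begin{enumerate}[(i)]
\item $\|\cE_\eps(z)\|_{L^p}\leq C_1(1+\eps\|z\|_1)$.
\item If $\|z_j\|_1$ is bounded and $\|z_j-z\|_0\to0$, then
$\cE_\eps(z_j)\to\cE_\eps(z)$ weakly in $L^p$.
\item If in addition $\eps_j\to0$, then $\cE_{\eps_j}(z_j)\to0$ weakly in $L^p$.
\end{enumerate}
In (ii) and (iii) it is understood that $\|z_j\|_0\leq\eta_0$.
\end{proposition}

\begin{proof}
We work in a chart and write $(g',K')=(g+h,K+k)$. Let
\[
U_A=\left(d\varphi_A\otimes2\ell_A^{-1/2}e_A,\;\ell_A^{1/2}e_A\right).
\]
This is characteristic for $g'$, and Lemma \ref{lemQuadratic} gives
\begin{equation}\label{eqQU}
Q(g')(U_A,U_A)=-(\ell_A,d\varphi_A).
\end{equation}
Put $u'=(\partial g',K')$ and $u^\eps=(\partial g^\eps,K^\eps)$. Differentiating
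\eqref{eqAnsatz}, we find
\begin{align}
u^\eps&=u'+\sqrt2\sum_Aa_A(w)\cos(\varphi_A/\eps)\,U_A+O(\eps),\label{eqU}\\
\partial_iu^\eps&=\partial_iu'-\frac{\sqrt2}{\eps}\sum_Aa_A(w)
\sin(\varphi_A/\eps)\,\partial_i\varphi_A\,U_A+O(1+\eps|\partial^2h|).
\label{eqDU}
\end{align}
We insert this into \eqref{eqQuasi}. The terms involving $F$ are bounded. The
terms of order $\eps^{-1}$ in \eqref{eqDU} are annihilated by $A^i(g')$, and
$A^i(g^\eps)-A^i(g')=O(\eps)$. Hence
$|\cE_\eps(z)|\leq C(1+\eps|\partial^2h|+\eps|\partial k|)$, which proves (i).

In view of (i), it is enough to prove (ii) and (iii) in the sense of
distributions. By \eqref{eqDiv}, the map $\Phi$ is continuous from
$C^1\times C^0$ to distributions, and (ii) follows. For (iii), note that
$g^{\eps_j}(z_j)\to g'$ uniformly. Up to errors which tend to zero uniformly,
the coefficients in \eqref{eqU} may be evaluated at the limit $z$, where they
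are continuous functions. The phases $\varphi_A$, $2\varphi_A$ and
$\varphi_A\pm\varphi_{A'}$ have no critical points on the relevant supports, by
Proposition \ref{propDecomp}(iii). By the Riemann--Lebesgue lemma, the
divergence terms in \eqref{eqDiv} make no contribution to the limit of
$\cE_{\eps_j}(z_j)$, while the quadratic terms contribute
$\sum_Aa_A(w)^2Q(g')(U_A,U_A)$. By \eqref{eqQU} this equals $-\cW(z)$, and it
cancels the last term in the definition of $\cE_\eps$.
\end{proof}

\section{The linearized problem}\label{secLinear}

Let $D\Phi$ be the linearization of $\Phi$ at $(g,K)$. The derivative of $\cW$
at $z=0$ is $(-\frac12\langle\Theta_0,h\rangle,0)+w$. We are thus led to the
operators
\[
\cL_0(h,k)=D\Phi(h,k)+\left(\tfrac12\langle\Theta,h\rangle,0\right),\qquad
\cL(h,k,w)=\cL_0(h,k)-w,
\]
which do not depend on $\tau$. The goal of this section is to invert $\cL$ from
the right without enlarging supports.

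We rely on the operator of Bogovski\u\i, whose use for the constraint equations
we learned from \cite{MOT}. Let $\vartheta\in C_c^\infty(\bR^n)$ have integral
one. By \cite[Section 3]{CM}, there are pseudodifferential operators
$\mathsf B^1,\dots,\mathsf B^n$ of order $-1$, acting on compactly supported
distributions, such that
\[
\partial_i\mathsf B^if=f-\vartheta\int f .
\]
Moreover, $\supp\mathsf B^if$ is contained in every closed convex set that
contains $\supp f$ and $\supp\vartheta$.

\begin{lemma}\label{lemParametrix}
There is a pseudodifferential operator $S\colon f\mapsto(h,k)$ with compactly
supported kernel, of order $-2$ in its first component and $-1$ in its second,
with the following property. If $\supp f\subset\overline D$, then
$\supp Sf\subset\overline D$ and $D\Phi\,Sf=f+\mathsf Rf$, where $\mathsf R$ is
a pseudodifferential operator of order $-1$.
\end{lemma}

\begin{proof}
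Cover $\overline D$ by finitely many coordinate balls, each of which meets $D$
in a ball or a half-ball. By a partition of unity it suffices to work in one of
them. Choose $\vartheta$ supported in this convex piece of $D$. In coordinates,
\[
D\Phi(h,k)=\left(\partial_i\partial_j\hat h^{ij},\;
g_{cj}\,\partial_i\hat k^{ij}\,dx^c\right)+\dots,
\]
where the dots are of order at most one in $h$ and of order zero in $k$, and
\[
\hat h^{ij}=\tfrac12(g^{ia}g^{jb}-g^{ij}g^{ab})h_{ab},\qquad
\hat k^{ij}=(g^{ia}g^{jb}-g^{ij}g^{ab})k_{ab}.
\]
The maps $h\mapsto\hat h$ and $k\mapsto\hat k$ are pointwise isomorphisms.
Write $f=(f^0,f^j)$, with the index raised, and set
\begin{align*}
\hat h^{ij}&=\tfrac12(\mathsf B^i\mathsf B^j+\mathsf B^j\mathsf B^i)f^0,\\
\hat k^{ij}&=\tfrac12(\mathsf B^if^j+\mathsf B^jf^i)
+\partial_c\left(\mathsf B^i\omega^{cj}+\mathsf B^j\omega^{ci}\right),
\end{align*}
where $\omega^{ij}=\frac12(\mathsf B^if^j-\mathsf B^jf^i)$. Both tensors are
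symmetric and have the required orders and supports. Modulo smoothing operators
we have $\partial_i\partial_j\hat h^{ij}=f^0$ and, since $\omega$ is
antisymmetric,
\[
\partial_i\hat k^{ij}=\tfrac12\partial_i(\mathsf B^if^j+\mathsf B^jf^i)
+\partial_c\omega^{cj}=\partial_i\mathsf B^if^j=f^j .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemDense}
The space $\cL_0(C_c^\infty(D))+C_c^\infty(B)$ is dense in $L^p(D)$.
\end{lemma}

\begin{proof}
Let a function $N$ and a vector field $Y$ in $L^{p'}(D)$ annihilate this space,
where $p'$ is the dual exponent. Then $(N,Y)=0$ on $B$ and $\cL_0^*(N,Y)=0$ in
$D$. After traces are eliminated, the latter system reads
\begin{equation}\label{eqKID}
\nabla_iY_j+\nabla_jY_i=-2NK_{ij},\qquad
\nabla^2N=\Upsilon(N,Y,\nabla Y),
\end{equation}
where $\Upsilon$ is linear with bounded coefficients. Korn's inequality and the
first equation give $Y\in W^{1,p'}_{loc}$. The second equation then gives
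$N\in W^{2,p'}_{loc}$. Differentiating the first equation and permuting the
indices, we can express $\nabla^2Y$ linearly in terms of $N$, $\nabla N$ and
$Y$. Thus $v=(N,\nabla N,Y,\nabla Y)$ belongs to $W^{1,p'}_{loc}$ and satisfies
$|\nabla v|\leq C|v|$ almost everywhere.

Suppose that $v$ vanishes on an open subset of a coordinate cube. Applying
Gr\"onwall's inequality along almost every line, in each coordinate direction
in turn, we see that $v$ vanishes on the cube. Since $v=0$ on $B$ and $D$ is
connected, it follows that $v=0$.
\end{proof}

\begin{proposition}\label{propInverse}
There are finite dimensional spaces $\cU\subset C_c^\infty(D)$ and
$\cV\subset C_c^\infty(B)$, and a bounded linear operator
$\cS\colon L^p(D)\to(Z,\|\cdot\|_1)$, such that $\cL\cS$ is the identity. Every
element of the range of $\cS$ has the form $(Su+v,w)$ with $u\in L^p(D)$,
$v\in\cU$ and $w\in\cV$.
\end{proposition}

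\begin{proof}
By Lemma \ref{lemParametrix}, the operator $\cL_0S$ on $L^p(D)$ is a compact
perturbation of the identity. Its range is therefore closed and of finite
codimension. By Lemma \ref{lemDense} we can choose $\cU$ and $\cV$ so that the
map
\[
L^p(D)\times\cU\times\cV\to L^p(D),\qquad(u,v,w)\mapsto\cL_0(Su+v)-w,
\]
is surjective. It has finite dimensional kernel, so it has a bounded right
inverse.
\end{proof}

\section{The existence of a vacuum replacement}\label{secExistence}

In this section we prove Theorem \ref{thMain}. The constants are chosen in the
following order: first a radius $\eta\leq\eta_0$, then $\tau$ and with it the
system of waves, and finally $\eps$.

\subsection{Setup}

We want to solve $\Phi(g^\eps(z),K^\eps(z))=\Phi(g,K)-\cT$. This equation is
equivalent to $G(z)+\cE_\eps(z)=0$, where
\[
G(z)=\Phi(g+h,K+k)-\Phi(g,K)+\cT-\cW(z).
\]
Note that $|G(0)|=|\cT-\cW_0|\leq\tau$.

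\begin{lemma}\label{lemNonlinear}
For $\|z\|_0\leq\eta_0$ we have
\[
G(z)=G(0)+\cL z+\cN(z)z,
\]
where $\cN(z)\colon(Z,\|\cdot\|_1)\to L^p(D)$ is linear and depends
continuously, in operator norm, on $z\in(Z,\|\cdot\|_0)$. Its norm is at most
$C(\|z\|_0+\tau)$, with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
Write $jz=(h,\nabla h,k,w)$. By \eqref{eqQuasi} and Taylor's formula,
\begin{align*}
G(z)-G(0)-\cL z={}&\left(P(g+h)-P(g)\right)(\nabla^2h,\nabla k)\\
&+N_1(x,jz)\,jz+\left(\tfrac12\langle\Theta_0-\Theta,h\rangle,0\right).
\end{align*}
Here $N_1$ is a smooth family of linear maps with $|N_1(x,jz)|\leq C|jz|$. The
constant is independent of $\tau$, because the second derivatives of $\cW$ in
$(h,w)$ are controlled by Proposition \ref{propDecomp}(ii) and (iv). We define
$\cN(z)z'$ by keeping the coefficients in this expression and replacing
$(\nabla^2h,\nabla k)$, the factor $jz$ and the last $h$ by the corresponding
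quantities for $z'$. The coefficients depend only on $jz$, and the claims follow.
\end{proof}

For all sufficiently small $\eta$ and $\tau$ we consequently have
\begin{equation}\label{eqHalf}
\|\cN(z)\cS\|_{L^p\to L^p}\leq\tfrac12\qquad\text{whenever }\|z\|_0\leq\eta .
\end{equation}
Having fixed $\eta$, we decrease $\tau$ so that
\begin{equation}\label{eqTau}
2\,\|\cS\|_{L^p\to(Z,\|\cdot\|_0)}\,\|G(0)\|_{L^p}\leq\eta/2 .
\end{equation}
We then fix the system of waves, and hence the constant $C_1$ of Proposition
\ref{propError}.

\subsection{The fixed point}

\begin{proposition}\label{propFixed}
For every sufficiently small $\eps>0$ there is $z$ in the range of $\cS$ such
that $\|z\|_0\leq\eta$ and $G(z)+\cE_\eps(z)=0$.
\end{proposition}

\begin{proof}
Let $C_2=2\|\cS\|_{L^p\to(Z,\|\cdot\|_1)}\left(\|G(0)\|_{L^p}+2C_1\right)$. The
set
\[
\cZ=\{z\in Z:\|z\|_0\leq\eta,\ \|z\|_1\leq C_2\}
\]
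is convex, and it is compact for $\|\cdot\|_0$. For $z\in\cZ$ define
\[
\cF_\eps(z)=-\cS\left(I+\cN(z)\cS\right)^{-1}\left(G(0)+\cE_\eps(z)\right).
\]
If $\eps C_2\leq1$, then $\|\cF_\eps(z)\|_1\leq C_2$ by \eqref{eqHalf} and
Proposition \ref{propError}(i).

The operator $\cS$ is compact as a map into $(Z,\|\cdot\|_0)$. Therefore, if
$z_j\to z$ in $\cZ$ and $f_j\to f$ weakly in $L^p$, then
\begin{equation}\label{eqCompact}
\left\|\cS(I+\cN(z_j)\cS)^{-1}f_j-\cS(I+\cN(z)\cS)^{-1}f\right\|_0\to0 .
\end{equation}
Together with Proposition \ref{propError}(ii), this shows that $\cF_\eps$ is
continuous for $\|\cdot\|_0$. We also claim that
\[
\sup_{z\in\cZ}\left\|\cS(I+\cN(z)\cS)^{-1}\cE_\eps(z)\right\|_0\to0
\qquad\text{as }\eps\to0 .
\]
Otherwise the norm would stay bounded away from zero along some $\eps_j\to0$
and $z_j\in\cZ$. By compactness we may assume that $z_j$ converges, and then
Proposition \ref{propError}(iii) and \eqref{eqCompact} give a contradiction.

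The claim and \eqref{eqTau} show that $\cF_\eps$ maps $\cZ$ to itself when
$\eps$ is small. By Schauder's theorem it has a fixed point $z$. Then $z=\cS f$,
where $f+\cN(z)\cS f=-G(0)-\cE_\eps(z)$. Since $f=\cL z$, Lemma
\ref{lemNonlinear} gives $G(z)+\cE_\eps(z)=0$.
\end{proof}

\subsection{Regularity and convergence}

\begin{proof}[Proof of Theorem \ref{thMain}]
Let $z=(h,k,w)$ be given by Proposition \ref{propFixed}. The data
$(g^\eps(z),K^\eps(z))$ coincide with $(g,K)$ outside $\overline D$ and satisfy
\begin{equation}\label{eqSolved}
\Phi\left(g^\eps(z),K^\eps(z)\right)=\Phi(g,K)-\cT
\end{equation}
almost everywhere on $M$. We show that they are smooth.

For fixed $\eps$ and $w$, the sums in \eqref{eqAnsatz} are smooth functions of
$x$ and $h(x)$. The sum in $g^\eps$ and its derivative with respect to $h$ are
$O(\eps)$. Hence \eqref{eqSolved} has the form
\[
P(g)(\nabla^2h,\nabla k)+q(x,h)(\nabla^2h,\nabla k)=F_1(x,h,\nabla h,k),
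\]
where $q$ and $F_1$ are smooth. We have $|q|\leq C\eta+C'\eps$, and only $C'$
depends on the system of waves.

Now $(h,k)=Su+v$ with $u\in L^p(D)$ and $v$ smooth. Thus
$(\nabla^2h,\nabla k)$ differs by a smooth term from $\mathsf Pu$, where
$\mathsf P$ is a fixed pseudodifferential operator of order zero. By Lemma
\ref{lemParametrix}, $P(g)\mathsf Pu=u+\mathsf R_1u$ with $\mathsf R_1$ of order
$-1$. We conclude that
\begin{equation}\label{eqReg}
u+q(x,h)\mathsf Pu=-\mathsf R_1u+F_2(x,h,\nabla h,k),
\end{equation}
with $F_2$ smooth. If $\eta$ was chosen small enough, and then $\eps$, we have
$\sup|q|\,\|\mathsf P\|_{L^p\to L^p}<1$. Suppose that $u\in W^{i,p}$ for some
$i\geq0$. Then $h\in W^{i+2,p}$ and $k\in W^{i+1,p}$. Since $p>n$, it follows
that $q(x,h)\in W^{i+2,p}_{loc}$ and that the right hand side of \eqref{eqReg}
is in $W^{i+1,p}$. Lemma \ref{lemRegularity} gives $u\in W^{i+1,p}$. By
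induction $u$ is smooth, and so are $h$, $k$ and the data \eqref{eqAnsatz}.

It remains to let $\eta\to0$. For each $\eta$ we may take $\eps$ as small as we
wish. By \eqref{eqAnsatz} and \eqref{eqU} we can therefore arrange that
$|g^\eps-g|\leq2\eta$ and that
\[
|\nabla g^\eps|+|K^\eps-K|\leq C\Big(1+\sum_Aa_A(w)|d\varphi_A|^{1/2}\Big).
\]
The right hand side is bounded independently of $\eta$, by Proposition
\ref{propDecomp}(ii) and (iv). The coefficients of $\cos(\varphi_A/\eps)$ in
$K^\eps$ are bounded in $C^1$ independently of $\eps$. After an integration by
parts, we can thus also arrange that
$|\int\langle K^\eps-K,\zeta\rangle|\leq C\eta\|\zeta\|_{C^1}$ for all test
tensors $\zeta$. The data obtained for $\eta=1/j$, with $j$ large, converge
weakly to $(g,K)$.
\end{proof}

\begin{remark}
Here is a first example. Let
$f_m=1-2mr^{2-n}-\frac{2\Lambda}{n(n-1)}r^2$, so that $f_m^{-1}dr^2+r^2\sigma$
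and $K=0$ are the Schwarzschild--Kottler data of mass $m$. Suppose that
$m_1<m_2$ and that $f_{m_2}>0$ on $[r_1,r_2]$. Replace $m$ by a nondecreasing
function $m(r)$ which equals $m_1$ near $r_1$ and $m_2$ near $r_2$. Then $J=0$
and $\mu=(n-1)r^{1-n}m'(r)$. Theorem \ref{thMain} yields vacuum data which have
mass $m_1$ for $r\leq r_1$ and mass $m_2$ for $r\geq r_2$. The masses need not
be small, the annulus may be arbitrarily thin, and it may be arbitrarily close
to the horizon.
\end{remark}

\section{Weak limits of vacuum data}\label{secLimits}

The fact that weak limits of vacuum data have nonnegative energy is in the
spirit of the work of Green and Wald \cite{GW}. We derive it from the following
form of compensated compactness, due to Tartar \cite{Tar} and G\'erard
\cite{Ger}. Suppose that $U_j\to0$ weakly in $L^2_{loc}$ and that $\mathcal PU_j$
is relatively compact in $H^{-1}_{loc}$, where $\mathcal P$ is a first order
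system with smooth real coefficients. Let $q(x,\cdot)$ be a quadratic form with
continuous coefficients which is nonnegative on the kernel of the principal
symbol of $\mathcal P$ at $(x,\xi)$, for all $\xi\neq0$. Then every
distributional limit of $q(x,U_j)$ is nonnegative.

\begin{proof}[Proof of Corollary \ref{corClosure}]
Assume that $\Phi(g,K)$ is causal, and let $U$ be as in the statement. Choose
nonnegative $\chi,\chi'\in C_c^\infty(M)$ such that $\chi=1$ on $U$, while
$\chi'$ vanishes on $U$ but not identically. Theorem \ref{thMain}, with
$\Omega=M$ and $\cT=\chi\Phi(g,K)+(\chi',0)$, gives data which are vacuum on $U$
and converge weakly to $(g,K)$.

Conversely, suppose that vacuum data $(g_j,K_j)$ converge weakly to $(g,K)$ in a
chart. The sequence $U_j=(\partial(g_j-g),K_j-K)$ is locally bounded and tends
to zero weakly. By \eqref{eqDiv}, $\partial_i(A^i(g)U_j)$ is the sum of a
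locally bounded sequence and of the divergence of a sequence which tends to
zero locally uniformly. It is therefore relatively compact in $H^{-1}_{loc}$.
In addition, the first component of $U_j$ is curl free. The kernel of the
symbol of this system at $\xi$ consists of the characteristic elements
$(\xi\otimes X,L)$. Passing to the limit in \eqref{eqDiv}, we obtain
\[
\Phi(g,K)=-\lim_{j\to\infty}Q(g)(U_j,U_j)
\]
in the sense of distributions. Let $v$ be a smooth vector field with
$|v|_g\leq1$, and let $q$ be the pairing of $-Q(g)$ with $(1,v)$. By Lemma
\ref{lemQuadratic}, its value on a characteristic element is
\[
\tfrac18|\xi|^2|X_T|^2+\tfrac12|L_T|^2+\tfrac12\langle X_T,L_T\rangle\,\xi(v)
\geq0 .
\]
Hence $\mu+J(v)\geq0$ for every such $v$, that is, $\mu\geq|J|_g$.
\end{proof}

\section{A converse to the positive mass theorem}\label{secConverse}

In this section $\Lambda=0$. We first join the two ends in Theorem
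\ref{thGluing} by an annulus filled with matter, and then remove the matter.
For a hypersurface with unit normal $\nu$, we denote by $H$ the tangential
divergence of $\nu$. Integrals over $\bS^{n-1}$ are written as $\oint$.

\subsection{Bending the end}

\begin{lemma}\label{lemBend}
Let $(g,K)$ be a vacuum end with Wang's asymptotics and mass aspect $\bM$. For
every large $R$ there are vacuum data on this end which coincide with $(g,K)$
outside $\{|r-R|<1\}$ and have the following properties on $\Sigma=\{r=R\}$.
The induced metric $\gamma$ satisfies
$\|R^{-2}\gamma-\sigma\|_{C^2(\sigma)}=O(R^{1-n})$, and for the outward normal
$\nu$ we have
\[
H=\frac{n-1}{R}-\frac{\bM}{R^{n-1}}+O(R^{-n}),\qquad
\pi(\nu,\cdot)=-\frac{\bM}{R^{n-1}}\,\nu^\flat+O(R^{-n}).
\]
\end{lemma}

\begin{proof}
We begin with the given data. A derivative on the unit sphere costs a factor
$R$ compared to a derivative with respect to $b$, so the estimate for $\gamma$
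follows from Definition \ref{defWang}. The same definition gives
\begin{align*}
H&=(n-1)\frac{\sqrt{1+R^2}}{R}-\frac n2R^{-n}\tr^\sigma\mathbf m+O(R^{-n-1}),\\
\tr^\Sigma K&=n-1+R^{-n}\tr^\sigma(\mathbf p-\mathbf m)+O(R^{-n-1}).
\end{align*}
The tangential part $\alpha$ of $K(\nu,\cdot)$ is $O(R^{-n})$. Let
$\kappa=R+\sqrt{1+R^2}$ and $\theta_\pm=H\pm\tr^\Sigma K$. Then
\begin{equation}\label{eqExpansions}
\begin{split}
\kappa^{-1}\theta_+&=(n-1)R^{-1}+O(R^{-n-1}),\\
\kappa\,\theta_-&=(n-1)R^{-1}-2R^{1-n}\bM+O(R^{-n}).
\end{split}
\end{equation}

By the theorem of Choquet-Bruhat \cite{CB52}, a neighborhood of $\Sigma$ in the
end embeds in a vacuum spacetime. Let $t$ be the Gaussian time coordinate of
this hypersurface, and let $s$ be the signed distance to $\Sigma$ within it.
Choose $v\in(-1,0)$ with $(1+v)/(1-v)=\kappa^{-2}$, and choose
$f\in C_c^\infty(\bR)$ with $f(0)=0$, $f'(0)=v$ and $\sup|f'|<1$. For small
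$\delta>0$ the graph $t=\delta f(s/\delta)$ is spacelike. It contains $\Sigma$
and differs from the original hypersurface only near $\Sigma$. We take the
vacuum data induced on this graph.

Along $\Sigma$, the two null normals $\nu\pm\partial_t$ have been multiplied by
the constants $\kappa^{\mp1}$. Thus $\gamma$ and $\alpha$ are unchanged, and the
new values of $\theta_\pm$ are given by \eqref{eqExpansions}. Since
$\pi(\nu,\cdot)=\alpha-(\tr^\Sigma K)\nu^\flat$, the lemma follows.
\end{proof}

\subsection{A linear problem on a flat annulus}

Let $W=\{\lambda\leq|x|\leq1\}\subset\bR^n$, with polar coordinates
$(r,\theta)$. In this subsection $D\Phi$ is the linearization at the flat data
$(\delta,0)$. We write $\dot H$ for the linearized mean curvature of a sphere
with respect to $\partial_r$, and $\dot\pi=k-(\tr k)\delta$.

\begin{lemma}\label{lemAnnulus}
Let $\bM_1,\bM_2$ be smooth functions on $\bS^{n-1}$ and let $c>0$. Put
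$e=\oint(\bM_2-\bM_1-2c)$ and $\vec q=\oint(\bM_2-\bM_1)\theta$, and assume
that $e>|\vec q|$. If $\lambda<1$ is close to $1$, there are smooth $(h,k)$ on
$W$ such that $D\Phi(h,k)$ is timelike everywhere, $h$ vanishes on
$T\partial W\times T\partial W$, and
\begin{align*}
\dot H&=-(\bM_2-c),&\dot\pi(\partial_r,\cdot)&=-\bM_2\,dr
&&\text{on }\{r=1\},\\
\dot H&=-\lambda^{1-n}(\bM_1+c),&
\dot\pi(\partial_r,\cdot)&=-\lambda^{1-n}\bM_1\,dr&&\text{on }\{r=\lambda\}.
\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: the matter.} We find a timelike pair $(\rho,I)$ on $W$ such that
\begin{align}
\int_WN\rho&=\oint\left(N(\theta)(\bM_2-c)-N(\lambda\theta)(\bM_1+c)\right),
\label{eqMomentN}\\
\int_WI(Y)&=-\oint\left(\bM_2\,\theta\cdot Y(\theta)
-\bM_1\,\theta\cdot Y(\lambda\theta)\right)\label{eqMomentY}
\end{align}
for all affine functions $N$ and all Euclidean Killing fields $Y$.

Since $e>|\vec q|$, there is a positive function $\rho_0$ on $\bS^{n-1}$ with
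$\oint\rho_0=e$ and $\oint\rho_0\theta=\vec q$; one can take a multiple of
$\exp(y\cdot\theta)$ for a suitable $y\in\bR^n$. The pair
$f_0=\rho_0\,(1,-\vec q/e)$ is timelike. For $\lambda=1$, the right hand sides
of \eqref{eqMomentN} and \eqref{eqMomentY} are the integrals of $f_0$ against
$(N,0)$ and $(0,Y)$ over the sphere. Indeed, this is immediate except for
rotations $Y$, and for these both sides vanish because
$\vec q\cdot Y(\vec q)=0$.

We look for $(\rho,I)$ in the form $(1-\lambda)^{-1}r^{1-n}f(\theta)$. As
$\lambda\to1$, the integrals of this pair against $(N,Y)$ converge to those of
$f$ over the sphere. The restriction of the pairs $(N,Y)$ to the sphere is
injective. We can therefore achieve \eqref{eqMomentN} and \eqref{eqMomentY} by
taking for $f-f_0$ such a restriction, which tends to zero as $\lambda\to1$.
Then $f$ is timelike for $\lambda$ close to $1$.

\medskip
\emph{Step 2: the tensor $k$.} We need $\divg\dot\pi=I$, with the prescribed
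values of $\dot\pi(\partial_r,\cdot)$ on $\partial W$. We seek $\dot\pi$ as the
symmetrized derivative of a vector field. This is the traction problem of
linear elasticity. By Korn's inequality and elliptic regularity, it has a
smooth solution provided that the flux of $\dot\pi(Y,\cdot)$ through
$\partial W$ equals $\int_WI(Y)$ for all Killing fields $Y$. This condition is
\eqref{eqMomentY}.

\medskip
\emph{Step 3: the tensor $h$.} For $h_0=\phi\,r^2\sigma$, with $\phi$ a function
on $W$, we have $\dot H=\frac{n-1}2\partial_r\phi$, and the first component of
$D\Phi(h_0,0)$ is
\[
\dot\mu=-\frac{n-1}{2}\,r^{-n}\partial_r(r^n\partial_r\phi)
-\frac{n-2}{2r^2}\left(\Delta^\sigma+n-1\right)\phi .
\]
On $\partial W$ we require $\phi=0$, and we choose $\partial_r\phi$ so that
$\dot H$ has the prescribed values. The higher radial derivatives can be
determined recursively so that $\rho-\dot\mu$ vanishes to infinite order on
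$\partial W$. Borel's lemma provides a smooth $\phi$ with these derivatives.
Integration by parts shows that, for $N=1$ and for $N=r\theta^i$,
\[
\int_WN\dot\mu=-\int_{\{r=1\}}N\dot H+\int_{\{r=\lambda\}}N\dot H .
\]
By \eqref{eqMomentN}, the function $\rho-\dot\mu$ is therefore orthogonal to all
affine functions.

A smooth function on $\bR^n$ which is supported in $W$ and has integral zero is
the divergence of a smooth vector field supported in $W$; see
\cite[Section 4]{CM}. Thus $\rho-\dot\mu=\partial_jV^j$, and
$\int V^j=-\int x^j(\rho-\dot\mu)=0$. Applying the same fact to each $V^j$ and
symmetrizing, we obtain $\rho-\dot\mu=\partial_i\partial_j\hat h_1^{ij}$ with
$\hat h_1$ smooth and supported in $W$. Let $h_1$ correspond to $\hat h_1$ as in
the proof of Lemma \ref{lemParametrix}. It vanishes to infinite order on
$\partial W$, so $h=h_0+h_1$ has the required boundary values, and
$D\Phi(h,k)=(\rho,I)$.
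\end{proof}

\subsection{Gluing the ends}

\begin{proof}[Proof of Theorem \ref{thGluing}]
Let $\bM_1,\bM_2$ be the two mass aspects. By hypothesis we can choose $c>0$
and smooth functions $\widetilde\bM_i$ with $|\widetilde\bM_i-\bM_i|\leq c/4$ to
which Lemma \ref{lemAnnulus} applies. Fix $\lambda\in(\frac34,1)$ and $(h,k)$ as
in that lemma.

Let $R$ be large and put $\epsilon=R^{2-n}$. Apply Lemma \ref{lemBend} to
$(g_1,K_1)$ at the radius $\lambda R$ and to $(g_2,K_2)$ at the radius $R$. Then
rescale both data sets by $(g,K)\mapsto(R^{-2}g,R^{-1}K)$, which preserves the
vacuum constraints. Put $s_1=\lambda$ and $s_2=1$. The two spheres now have
induced metrics $s_i^2\sigma+o(\epsilon)$ in $C^2$, and
\[
H=\frac{n-1}{s_i}-\epsilon s_i^{1-n}\bM_i+o(\epsilon),\qquad
\pi(\nu,\cdot)=-\epsilon s_i^{1-n}\bM_i\,\nu^\flat+o(\epsilon).
\]
On the annulus $W$ we take the data
\[
g_W=\delta+\epsilon h+h_R,\qquad K_W=\epsilon k,
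\]
where $h_R$ is chosen so that $g_W$ induces exactly these two metrics on
$\partial W$ and $\|h_R\|_{C^2}=o(\epsilon)$. Then
$\Phi(g_W,K_W)=\epsilon D\Phi(h,k)+o(\epsilon)$ is timelike on $W$ when $R$ is
large.

We insert $W$ between the part of the first data set which lies inside the
first sphere and the part of the second which lies outside the second sphere.
Along each sphere, compute the mean curvatures with respect to the normal
pointing out of $W$. By Lemma \ref{lemAnnulus}, the mean curvature in $W$
exceeds that in the vacuum region by at least
$\frac34c\,\epsilon s_i^{1-n}+o(\epsilon)$. The two values of $\pi(\nu,\cdot)$
differ by at most $\frac14c\,\epsilon s_i^{1-n}+o(\epsilon)$. For large $R$,
Lemma \ref{lemSmoothing} therefore applies at both spheres.

We obtain smooth data on a manifold diffeomorphic to $M$. The pair $\Phi$ is
causal, is supported in $W$, and is timelike somewhere. We apply Theorem
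\ref{thMain}, with $\cT=\Phi$ and with $\Omega$ a slightly larger open annulus.
Undoing the rescaling, we obtain the required vacuum data.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corConverse}]
For (i)$\Rightarrow$(iii), apply Theorem \ref{thGluing} with
$(M,g_1,K_1)=(\bR^n,b,b)$, the unit hyperboloid in Minkowski spacetime, whose
mass vector is zero. The implication (iii)$\Rightarrow$(ii) is trivial. Since
$\bR^n$ is spin, (ii)$\Rightarrow$(i) follows from Theorem \ref{thPMT}.
\end{proof}

\appendix

\section{A regularity lemma}

\begin{lemma}\label{lemRegularity}
Let $p>n$ and $i\geq0$. Let $\mathsf P$ be a pseudodifferential operator of
order zero between tensor bundles, with compactly supported kernel, and let
$q\in W^{i+2,p}_{loc}$ satisfy $\sup|q|\,\|\mathsf P\|_{L^p\to L^p}<1$. If
$u\in W^{i,p}$ has compact support and $u+q\mathsf Pu\in W^{i+1,p}$, then
$u\in W^{i+1,p}$.
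\end{lemma}

\begin{proof}
Let first $i=0$. Denote by $\tau_t$ the pull-back under the flow of a smooth
vector field with compact support. The commutator of $\mathsf P$ with a Lie
derivative has order zero, and $q\in C^1$. Hence
$[\tau_t,q\mathsf P]=O(t)$ as an operator on $L^p$. Consequently,
\[
(I+q\mathsf P)(\tau_tu-u)=(\tau_t-I)(u+q\mathsf Pu)-[\tau_t,q\mathsf P]u
\]
is $O(t)$ in $L^p$. Since $I+q\mathsf P$ is invertible on $L^p$, we get
$\|\tau_tu-u\|_{L^p}=O(t)$. This holds for every such vector field, so
$u\in W^{1,p}$.

For $i\geq1$, let $v\in L^p$ be an $i$-fold Lie derivative of $u$. Then
$v+q\mathsf Pv$ differs from the same derivative of $u+q\mathsf Pu$ by a sum of
terms $q'\mathsf P'u$. Here $q'$ is a derivative of $q$ of order at most $i$, and
$\mathsf P'$ has order at most $i-1$. These terms belong to $W^{1,p}$, so the
first case shows that $v\in W^{1,p}$.
\end{proof}

\section{Smoothing a corner}

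The following lemma is a version for initial data of the smoothing arguments of
Miao \cite{Miao} and of Brendle, Marques and Neves \cite{BMN}.

\begin{lemma}\label{lemSmoothing}
Let $(g^0,K^0)$ be vacuum data on a neighborhood of a compact two-sided
hypersurface $\Sigma$. Let $(g^1,K^1)$ be data on a one-sided closed
neighborhood of $\Sigma$ such that $\Phi(g^1,K^1)$ is timelike. Assume that both
metrics induce the same metric on $\Sigma$ and that
\begin{equation}\label{eqCorner}
H^1-H^0>\left|\pi^1(\nu,\cdot)-\pi^0(\nu,\cdot)\right|,
\end{equation}
where $\nu$ points out of the second neighborhood. Identify the two collars by
their Gaussian coordinates. Then there are smooth data satisfying the dominant
energy condition which equal $(g^0,K^0)$ on the side to which $\nu$ points, and
which equal $(g^1,K^1)$ on the other side outside an arbitrarily thin collar.
\end{lemma}

\begin{proof}
In Gaussian coordinates we have $g^a=ds^2+\gamma^a_s$ for $a=0,1$, where
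$\nu=-\partial_s$ and $(g^1,K^1)$ is defined for $s\geq0$. We may write
$\gamma^1_s-\gamma^0_s=s\Gamma_s$ with $\Gamma_s$ smooth. For a function
$\phi(s)$ consider the data
\[
g=g^0+\phi\,\Gamma_s,\qquad K=K^0+\phi'\,(K^1-K^0).
\]
By \eqref{eqQuasi},
\[
\Phi(g,K)=F(s,x,\phi,\phi')+\phi''\,V(s,x,\phi),
\]
where $F$ and $V$ are smooth, $F(s,x,0,0)=0$, and $F(s,x,s,1)=\Phi(g^1,K^1)$. At
$s=\phi=0$ we have
\[
V=\left(H^1-H^0,\;-(\pi^1-\pi^0)(\nu,\cdot)\right).
\]
By \eqref{eqCorner}, $V$ is uniformly timelike for small $s$ and $\phi$.

Let $\psi$ be a smooth function with $\psi=0$ on $(-\infty,0]$, $\psi=1$ on
$[1,\infty)$, $\psi'>0$ on $(0,1)$, and $\psi'/\psi\to\infty$ at $0$. Put
$c_0=\int_0^1(1-\psi)$. Given a small $\eta>0$, let $\zeta\geq0$ be a smooth
function with integral one and support in $(\eta/2,\eta)$. Define
\[
\phi(s)=\int_0^s\left(\psi(t/\kappa)+c_0\kappa\,\zeta(t)\right)dt,
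\qquad0<\kappa<\eta/2 .
\]
Then $\phi=0$ for $s\leq0$ and $\phi=s$ for $s\geq\eta$. Let $s_*$ be defined by
$\psi(s_*)=1-\eta$. If $\kappa$ is small enough, then
\begin{align*}
&0\leq\phi\leq\phi'\leq\eta\,\phi''&&\text{on }[0,\kappa s_*],\\
&|\phi-s|\leq\eta,\quad|\phi'-1|\leq\eta,\quad\phi''\geq-\eta
&&\text{on }[\kappa s_*,\eta].
\end{align*}
On the first interval $|F|\leq C\phi'\leq C\eta\,\phi''$, so $\Phi(g,K)$ is
causal if $\eta$ is small. On the second interval, $\Phi(g,K)$ is the sum of
$\Phi(g^1,K^1)$, a nonnegative multiple of $V$, and a term of size $O(\eta)$. It
is therefore timelike if $\eta$ is small. The constants here do not depend on
$\eta$ or $\kappa$, and the lemma follows.
\end{proof}

\begin{thebibliography}{HKLZ26}

\bibitem[BMN11]{BMN} S.~Brendle, F.~C.~Marques, and A.~Neves,
\emph{Deformations of the hemisphere that increase scalar curvature}, Invent.
Math. \textbf{185} (2011), 175--197.

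\bibitem[BW26]{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for
the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem[Bur89]{Bur} G.~A.~Burnett, \emph{The high-frequency limit in general
relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.

\bibitem[CB52]{CB52} Y.~Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour
certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires},
Acta Math. \textbf{88} (1952), 141--225.

\bibitem[CB69]{CB69} Y.~Choquet-Bruhat, \emph{Construction de solutions
radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys.
\textbf{12} (1969), 16--35.

\bibitem[CD03]{CD} P.~T.~Chru\'sciel and E.~Delay, \emph{On mapping properties
of the general relativistic constraints operator in weighted function spaces,
with applications}, M\'em. Soc. Math. Fr. \textbf{94} (2003).

\bibitem[CH03]{CH} P.~T.~Chru\'sciel and M.~Herzlich, \emph{The mass of
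asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. \textbf{212}
(2003), 231--264.

\bibitem[Cor00]{Cor} J.~Corvino, \emph{Scalar curvature deformation and a
gluing construction for the Einstein constraint equations}, Comm. Math. Phys.
\textbf{214} (2000), 137--189.

\bibitem[CS06]{CS} J.~Corvino and R.~Schoen, \emph{On the asymptotics for the
vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73}
(2006), 185--217.

\bibitem[CM10]{CM} M.~Costabel and A.~McIntosh, \emph{On Bogovski\u\i\ and
regularized Poincar\'e integral operators for de Rham complexes on Lipschitz
domains}, Math. Z. \textbf{265} (2010), 297--320.

\bibitem[CR22]{CR} S.~Czimek and I.~Rodnianski, \emph{Obstruction-free gluing
for the Einstein equations}, arXiv:2210.09663.

\bibitem[G\'er91]{Ger} P.~G\'erard, \emph{Microlocal defect measures}, Comm.
Partial Differential Equations \textbf{16} (1991), 1761--1794.

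\bibitem[GW11]{GW} S.~R.~Green and R.~M.~Wald, \emph{New framework for
analyzing the effects of small scale inhomogeneities in cosmology}, Phys. Rev.
D \textbf{83} (2011), 084020.

\bibitem[HJZ24]{HJZ} S.~Hirsch, H.~C.~Jang, and Y.~Zhang, \emph{Rigidity of
asymptotically hyperboloidal initial data sets with vanishing mass}, preprint,
2024.

\bibitem[HKLZ26]{HKLZ} S.~Hirsch, M.~Khuri, M.~Lesourd, and Y.~Zhang, \emph{The
hyperboloidal and spacetime positive mass theorem in all dimensions},
arXiv:2604.24746.

\bibitem[HL18]{HL} C.~Huneau and J.~Luk, \emph{High-frequency backreaction for
the Einstein equations under polarized $\mathbb U(1)$-symmetry}, Duke Math. J.
\textbf{167} (2018), 3315--3402.

\bibitem[HL24]{HLsurvey} C.~Huneau and J.~Luk, \emph{High-frequency solutions to
the Einstein equations}, Classical Quantum Gravity \textbf{41} (2024).

\bibitem[Isa68]{Isa} R.~A.~Isaacson, \emph{Gravitational radiation in the limit
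of high frequency. II}, Phys. Rev. \textbf{166} (1968), 1272--1280.

\bibitem[Loh99]{Loh} J.~Lohkamp, \emph{Scalar curvature and hammocks}, Math.
Ann. \textbf{313} (1999), 385--407.

\bibitem[LR20]{LR} J.~Luk and I.~Rodnianski, \emph{High-frequency limits and
null dust shell solutions to the Einstein equations}, arXiv:2009.08968.

\bibitem[Lun23]{Lun} D.~Lundberg, \emph{On Jang's equation and the positive mass
theorem for asymptotically hyperbolic initial data sets with dimensions above
three and below eight}, preprint, 2023.

\bibitem[MOT23]{MOT} Y.~Mao, S.-J.~Oh, and Z.~Tao, \emph{Initial data gluing in
the asymptotically flat regime via solution operators with prescribed support
properties}, arXiv:2308.13031.

\bibitem[Mia02]{Miao} P.~Miao, \emph{Positive mass theorem on manifolds
admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6}
(2002), 1163--1182.

\bibitem[Sak21]{Sak} A.~Sakovich, \emph{The Jang equation and the positive mass
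theorem in the asymptotically hyperbolic setting}, Comm. Math. Phys.
\textbf{386} (2021), 903--973.

\bibitem[SY79]{SY1} R.~Schoen and S.-T.~Yau, \emph{On the proof of the positive
mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979),
45--76.

\bibitem[SY81]{SY2} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass
theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem[Tar90]{Tar} L.~Tartar, \emph{$H$-measures, a new approach for studying
homogenisation, oscillations and concentration effects in partial differential
equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 193--230.

\bibitem[Tou23]{Tou1} A.~Touati, \emph{High-frequency solutions to the
constraint equations}, Comm. Math. Phys. \textbf{402} (2023).

\bibitem[Tou24]{Tou2} A.~Touati, \emph{The reverse Burnett conjecture for null
dusts}, preprint, 2024.

\bibitem[Tsa26]{Tsang} T.-Y.~Tsang, \emph{Positive mass theorem for initial data
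sets with arbitrary ends}, arXiv:2604.26978.

\bibitem[Wan01]{Wang} X.~Wang, \emph{The mass of asymptotically hyperbolic
manifolds}, J. Differential Geom. \textbf{57} (2001), 273--299.

\bibitem[Wit81]{Witten} E.~Witten, \emph{A new proof of the positive energy
theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}

\end{document}
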